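\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Ranks and finite quotients of arithmetic groups]
{Ranks and Finite Quotients of\\ Higher-Rank Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

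\begin{document}

\begin{abstract}
We show that the minimal number of generators $d(\Gamma)$ of an
irreducible higher-rank lattice is not determined by its profinite
completion $\wh\Gamma$, and can exceed $d(\wh\Gamma)$.  The examples are
subgroups of Hilbert modular groups with $d(\wh\Gamma)=2$.  In the opposite
direction, we prove that if $\Gamma$ has finite index in $\SL_n(\Z)$,
$n\ge6$, then
\[
 d(\Gamma)=d(\wh\Gamma)\qquad\text{whenever }d(\wh\Gamma)\ge3.
\]
More precisely, for $k\ge\max\{3,d(\wh\Gamma)\}$, every generating
$k$-tuple of a finite quotient of such a group lifts to a generating
$k$-tuple of the group itself.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The \emph{rank} $d(\Gamma)$ of a finitely generated group $\Gamma$ is the
least size of a generating set.  Its \emph{profinite rank} is
\[
 d(\wh\Gamma)=\max\{d(Q):Q\text{ a finite quotient of }\Gamma\},
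\]
which is also the least number of topological generators of the profinite
completion.  Clearly $d(\wh\Gamma)\le d(\Gamma)$.  The problem considered
here is whether the finite quotients of a higher-rank lattice account for
its rank.

There are three forms of this problem, in increasing order of strength.
The rank is \emph{determined} within a class of groups if two members with
isomorphic profinite completions have equal ranks.  It is \emph{detected}
if $d(\Gamma)=d(\wh\Gamma)$.  Finally, generating $k$-tuples \emph{lift} if,
for every epimorphism of $\Gamma$ onto a finite group $Q$, every generating
$k$-tuple of $Q$ is the image of one of $\Gamma$.  Lifting for
$k=d(\wh\Gamma)$ implies detection.  By a lemma of Gasch\"utz
\cite{Gaschutz}, lifting always holds for a $k$-generated profinite group.
For discrete groups it fails already for $\Z^k$.

Noskov \cite{Noskov} constructed residually finite groups whose rank is not
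detected, and Linnell and Warhurst \cite{LW} proved that
$d(\Gamma)\le d(\wh\Gamma)+1$ for polycyclic groups.  Sharma and
Venkataramana \cite{SV} showed that every irreducible non-uniform
higher-rank lattice has a three-generated subgroup of finite index.
Lubotzky and Slutsky \cite{LS} deduced that such lattices satisfy
\begin{equation}\label{eq:known}
 d(\wh\Gamma)\le d(\Gamma)\le d(\wh\Gamma)+3,
\end{equation}
and based their bounds for the rank in terms of the covolume on this
inequality.  For finite-index subgroups of $\SL_n(\Z)$, $n\ge3$, Meiri
\cite{Meiri} answered a question of Lubotzky by finding two-generated
subgroups of finite index, which lowers the error term.  These arguments
generate a finite quotient and a deep congruence subgroup by separate
elements.  They leave open whether any error term is needed.

We remove the error term for $\SL_n(\Z)$, $n\ge6$, except when the profinite
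rank is two, and we do so in the strongest of the three forms.

\begin{theorem}\label{thm:main}
Let $n\ge6$, let $\Gamma$ have finite index in $\SL_n(\Z)$, and let
$k\ge\max\{3,d(\wh\Gamma)\}$.  Then every generating $k$-tuple of a finite
quotient of $\Gamma$ lifts to a generating $k$-tuple of $\Gamma$.  In
particular,
\[
 d(\Gamma)=d(\wh\Gamma)\qquad\text{whenever }d(\wh\Gamma)\ge3.
\]
\end{theorem}

For example, every generating triple of $\SL_n(\Z/m\Z)$, $n\ge6$, is the
reduction of a generating triple of $\SL_n(\Z)$.

For irreducible higher-rank lattices in general, the answer is negative
even in the weakest form, and the failure occurs at profinite rank two.
Recall that if $\OO$ is the ring of integers of a totally real field $K$,
then $\SL_2(\OO)$ is an irreducible non-uniform lattice in
$\SL_2(\mathbb R)^{[K:\Q]}$.

\begin{theorem}[Hilbert modular groups]\label{thm:hilbert}
Let $K\ne\Q$ be a totally real number field with ring of integers $\OO$.
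\begin{enumerate}[label=(\roman*)]
\item There is a finite-index subgroup $\Gamma\le\SL_2(\OO)$ with
      $d(\wh\Gamma)=2<d(\Gamma)$.
\item If $K$ is the cyclic cubic field of conductor $313$, there are
      finite-index subgroups $\Gamma,\Gamma'\le\SL_2(\OO)$ with
      $\wh\Gamma\cong\wh{\Gamma'}$ and $d(\Gamma)=2<d(\Gamma')$.
\end{enumerate}
\end{theorem}

Thus the error term in \eqref{eq:known} cannot be dropped.  We do not
decide whether the rank is always detected in $\SL_n(\Z)$, $n\ge3$.  The
cases left open are $n=3,4,5$, and $n\ge6$ with $d(\wh\Gamma)=2$.  In the
last case Theorem~\ref{thm:main} gives $d(\Gamma)\in\{2,3\}$.

\subsection{Sketch of proof}
Lift the first two members of the given tuple so that they generate a
Zariski-dense subgroup $\Lambda$.  Density of the whole tuple in
$\wh\Gamma$ is then ensured by a congruence condition $z\equiv g\pmod M$ on
the third member.  The task is to choose $z$ in this residue class so that
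$\langle\Lambda,z\rangle$ has finite index
(Proposition~\ref{prop:completion}).  By a criterion of Venkataramana, it
suffices to produce two independent commuting transvections.  However,
every matrix in the residue class may have irreducible characteristic
polynomial.  So the transvections must be longer words in $z$ and
$\Lambda$.

We choose $a\in\Lambda$ whose centralizer in the ring $M_n(\Z)$ contains a
matrix $t\equiv g\pmod M$ of prime determinant $q$.  We then correct the
determinant by a perturbation of rank one:
\[
 z=t+q^{-1}v\varphi t,\qquad \varphi v=1-q,
\]
where $v$ is a column and $\varphi$ is a row.  Since $t$ commutes with $a$,
the commutator $\gamma=a^{-1}zaz^{-1}$ differs from the identity by a matrix
of rank at most two, whatever the residue class was.

Next we fix a generic $c\in\Lambda$ and require it to carry the image of
$\gamma-1$ into the kernel of $\gamma-1$.  Then $\gamma$ and
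$c\gamma c^{-1}$ generate a solvable group, which generically contains the
desired transvections.  For fixed $v$, all our requirements form a system
of five linear equations in $\varphi$.  When $n\ge6$, this system
degenerates only for $v$ in a set of codimension at least two.  That allows
us to choose $v$ so that it is solvable at every prime, and hence over
$\Z$.

Theorem~\ref{thm:hilbert} rests on the opposite phenomenon.  Reducible pairs
in $\SL_2$ form a hypersurface, given by $\det(xy-yx)=0$.  For a generating
pair of $\Gamma$, the valuations of $\det(xy-yx)$ and some of its quadratic
characters are dictated by the closure of $\Gamma$ in $\SL_2(\wh\OO)$.  In
Section~\ref{sec:hilbert} we arrange that no element of $\OO$ has these
local invariants.

\section{The arithmetic input}\label{sec:input}

Until Section~\ref{sec:hilbert}, assume that $n\ge6$.  Write $G(m)$ and
$G_\ell(m)$ for the kernels of reduction modulo $m$ in $\SL_n(\Z)$ and
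$\SL_n(\Z_\ell)$.  Reduction $\SL_n(\Z)\to\SL_n(\Z/m\Z)$ is surjective.  We
use the following published results.

\begin{proposition}[Known results]\label{prop:input}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every finite-index subgroup $\Gamma\le\SL_n(\Z)$ contains some $G(m)$.
      Hence $\wh\Gamma$ is the closure of $\Gamma$ in $\SL_n(\wh\Z)$
      \cite{BLS,Mennicke}.
\item A finitely generated Zariski-dense subgroup of $\SL_n(\Z)$ has open
      closure in $\SL_n(\wh\Z)$ \cite{Nori,Weisfeiler}.
\item For a prime $\ell\ge5$, no proper closed subgroup of $\SL_n(\Z_\ell)$
      maps onto $\SL_n(\F_\ell)$ \cite{Weigel}.
\item Every non-scalar element of $\SL_n(\F_\ell)$ belongs to a generating
      pair \cite{GK}.
\item If a Zariski-dense subgroup of $\SL_n(\Z)$ contains unipotent elements
      $u,u'$ with $\rank(u-1)=1$ and $\langle u,u'\rangle\cong\Z^2$, then it
      has finite index \cite[Theorem~3.7]{Venkataramana}.
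\item Let $F$ be a number field and $N\ge1$.  For every class in
      $(\OO_F/N\OO_F)^\times$, infinitely many prime ideals of degree one
      have a totally positive generator in that class
      \cite[Chapter~VII, \S13]{Neukirch}.
\end{enumerate}
\end{proposition}

Part (d) is stated in \cite{GK} for the simple quotient, and passes to the
perfect central extension.  Part (f) is Dirichlet's theorem for ray classes.

\begin{lemma}[Density criterion]\label{lem:density}
Let $\Gamma$ have finite index in $\SL_n(\Z)$.  Every positive integer has a
multiple $m$ such that $6\mid m$, $G(m)\le\Gamma$, and the following holds.
A subgroup $H\le\Gamma$ is dense in $\wh\Gamma$ if it maps onto
$\Gamma/G(m)$ and onto $\SL_n(\F_\ell)$ for every prime $\ell\nmid m$.
\end{lemma}

\begin{proof}
Start with a multiple $m$ such that $6\mid m$ and $G(m)\le\Gamma$, and let
$S$ be its set of prime divisors.  Then
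\begin{equation}\label{eq:product}
 \wh\Gamma=\Gamma_S\times\prod_{\ell\notin S}\SL_n(\Z_\ell),
\end{equation}
where $\Gamma_S$ has the open normal subgroup $\prod_{\ell\in S}G_\ell(m)$.
Each $G_\ell(m)$ here is a finitely generated pro-$\ell$ group, so this
product has open Frattini subgroup.  Hence the Frattini subgroup
$\Phi(\Gamma_S)$ is open, and $\Gamma_S$ has only finitely many finite simple
quotients.

By Proposition~\ref{prop:input}(c), the only finite simple quotient of
$\SL_n(\Z_\ell)$, $\ell\ge5$, is $\PSL_n(\F_\ell)$.  After multiplying $m$ by
finitely many primes, we may therefore assume that no two factors in
\eqref{eq:product} have a common simple quotient.  Now replace $m$ by a
power for which $\prod_{\ell\in S}G_\ell(m)\le\Phi(\Gamma_S)$.  The closure
of $H$ then projects onto every factor of \eqref{eq:product}, and by
Goursat's lemma it is the whole product.
\end{proof}

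The next lemma is a form of strong approximation for affine space with a
subset of codimension two removed; compare \cite{CX}.  We give the short
proof.

\begin{lemma}[Coprime values]\label{lem:coprime}
Let $f=(f_1,\ldots,f_r)$ be polynomials in $\Z[X_1,\ldots,X_n]$ whose common
zero set $Z$ over $\overline\Q$ has codimension at least two.  Let $S$ be a
finite set of primes such that $f$ takes a nonzero value on $\F_\ell^n$ for
every $\ell\notin S$.  For $\ell\in S$, let $\Omega_\ell\subset\Z_\ell^n$ be
nonempty and open.  Then the vectors $v\in\Z^n$ satisfying
\[
 v\in\Omega_\ell\quad(\ell\in S),
 \qquad
 f(v)\not\equiv0\pmod\ell\quad(\ell\notin S)
\]
form a Zariski-dense set.
\end{lemma}

\begin{proof}
Let $h$ be a nonzero polynomial.  Choose an integer $N$ with all prime
factors in $S$, and a coset of $N\Z^n$ contained in every $\Omega_\ell$.
This coset is Zariski dense, so it contains some $v_0\notin Z$ with
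$h(v_0)\ne0$.  Let $T$ be the finite set of primes $\ell\notin S$ with
$f(v_0)\equiv0\pmod\ell$.

The lines joining $v_0$ to points of $Z$ lie in a proper subvariety.  By the
Chinese remainder theorem, there is $v_1\equiv v_0\pmod N$, different from
$v_0$ and outside this subvariety, with $f(v_1)\not\equiv0\pmod\ell$ for all
$\ell\in T$.  Put $v_s=v_0+s(v_1-v_0)$.  The polynomials $f_i(v_s)\in\Z[s]$
have no common root, so the ideal they generate contains an integer
$e\ne0$.  For each prime $\ell\notin S$ dividing $e$, one of the residues
$s\equiv0,1\pmod\ell$ gives $f(v_s)\not\equiv0\pmod\ell$.  Thus $v_s$
satisfies the required conditions for infinitely many integers $s$.  All
but finitely many of them have $h(v_s)\ne0$.
\end{proof}

\section{Commutators of rank two}\label{sec:commutators}

In this section and the next, varieties are taken over $\overline\Q$.  Fix
$a\in\SL_n(\Z)$ with distinct eigenvalues.  For a column $v$ and a row
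$\varphi$ with $q=1-\varphi v\ne0$, put
\begin{equation}\label{eq:sigma}
 \sigma=1+q^{-1}v\varphi,
 \qquad\text{so that}\qquad
 \sigma^{-1}=1-v\varphi,\quad \det\sigma=q^{-1},
\end{equation}
and put
\begin{equation}\label{eq:gamma}
 \gamma=a^{-1}\sigma a\sigma^{-1}
       =\bigl(1+q^{-1}(a^{-1}v)(\varphi a)\bigr)(1-v\varphi).
\end{equation}
The matrix $\gamma-1$ has image in $P$ and vanishes on $W$, where
\[
 P=\operatorname{span}(v,a^{-1}v),
 \qquad
 W=\ker\varphi\cap\ker(\varphi a).
\]

For $c\in\SL_n$, consider the $n\times5$ matrix
\[
 B_c(v)=\bigl(v,\ cv,\ ca^{-1}v,\ acv,\ aca^{-1}v\bigr).
\]
The conditions $\varphi v=1-q$ and $cP\subset W$ together say that
\begin{equation}\label{eq:system}
 \varphi B_c(v)=(1-q,0,0,0,0).
\end{equation}
Write $\gamma'=c\gamma c^{-1}$.  We call $(c,v,\varphi)$
\emph{nondegenerate} if $\varphi v\ne1$ and the four matrices
\begin{equation}\label{eq:four}
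 (\gamma')^i(\gamma'-1)(\gamma-1)\gamma^j,\qquad i,j\in\{0,1\},
\end{equation}
are linearly independent.  This is a Zariski-open condition.

\begin{lemma}[Commuting transvections]\label{lem:transvections}
Let $(c,v,\varphi)$ be a rational nondegenerate triple satisfying
\eqref{eq:system}.  Every Zariski-dense subgroup $\Delta\le\SL_n(\Z)$
containing $\gamma$ and $\gamma'$ has finite index.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the space of rational matrices which vanish on $W$ and
have image in $cP$.  Its dimension is at most four.  It is stable under left
multiplication by $\gamma'$ and right multiplication by $\gamma$.  Since
$cP\subset W$, all $N,N'\in\mathcal N$ satisfy
\[
 NN'=0,\qquad \gamma N=N,\qquad N\gamma'=N.
\]
Hence $\mathcal N_\Delta=\{N\in\mathcal N:1+N\in\Delta\}$ is an additive
group, and
\[
 (\gamma')^i(1+N)(\gamma')^{-i}=1+(\gamma')^iN,
 \qquad
 \gamma^{-j}(1+N)\gamma^j=1+N\gamma^j.
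\]

Put $N_0=(\gamma'-1)(\gamma-1)\in\mathcal N$.  As
$(\gamma-1)(\gamma'-1)=0$, we have $\gamma'\gamma=\gamma\gamma'+N_0$, and
therefore
\[
 \gamma'\gamma(\gamma')^{-1}\gamma^{-1}=1+N_0\gamma^{-1}.
\]
It follows that $\mathcal N_\Delta$ contains the four matrices
\eqref{eq:four}.  So $\mathcal N$ has dimension four, and every element of
$\mathcal N$ has a positive integer multiple in $\mathcal N_\Delta$.  In
particular, $\mathcal N_\Delta$ contains two linearly independent matrices
of rank one.  Apply Proposition~\ref{prop:input}(e).
\end{proof}

\section{Generic conjugators}\label{sec:generic}

Put $Z_c=\{v:\rank B_c(v)<5\}$.

\begin{lemma}[General position]\label{lem:generic}
All $c$ in a nonempty Zariski-open subset of $\SL_n$ have the following
properties.
\begin{enumerate}[label=(\alph*)]
\item The set $Z_c$ has codimension at least two.
\item For every left eigenvector $\eta$ of $a$, there is $v\notin Z_c$ with
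      $\eta B_c(v)=(1,0,0,0,0)$.
\item For all but finitely many $q$, there is a nonempty Zariski-open set of
      vectors $v\notin Z_c$ for which \eqref{eq:system} has a solution
      $\varphi$ with $(c,v,\varphi)$ nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\SL_n$ is irreducible, we may treat the properties separately.

(a) It suffices to show that $\{(c,v):v\in Z_c\}$ has codimension at least
two.  The vectors $v$ with $\dim P<2$ form finitely many lines, so fix $v$
with $\dim P=2$.  The orbit map $c\mapsto(w_1,w_2)=(cv,ca^{-1}v)$ has
equidimensional fibers and is onto the set of independent pairs.  We have
$v\in Z_c$ exactly when
\[
 f_1(a)w_1+f_2(a)w_2=\alpha v
\]
for a scalar $\alpha$ and polynomials $f_1,f_2$ of degree at most one, not
both zero.  Regard $(\alpha,f_1,f_2)$ as a point of $\mathbb P^4$.  If no
eigenvalue of $a$ is a common root of $f_1,f_2$, the left side has rank $n$
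as a linear map of $(w_1,w_2)$.  Otherwise it has rank $n-1$, and
$(\alpha,f_1,f_2)$ lies in one of $n$ projective planes.  The pairs in
question thus have codimension at least $\min\{n-4,n-3\}\ge2$.

(b) Up to scalars there are $n$ choices of $\eta$; fix one.  The condition
on $v$ reads $\eta v=1$, $\eta cv=\eta ca^{-1}v=0$.  Over the open set of
those $c$ for which $\eta,\eta c,\eta ca^{-1}$ are independent, its solutions
form an affine bundle.  The projection of this bundle is open, so one
example with $v\notin Z_c$ is enough.

Choose $v$ with $\eta v=1$ and $\dim P=2$.  Choose a nonzero row $\xi$ which
vanishes on $P$ and is not a left eigenvector.  Let $e_1,\ldots,e_4$ be
independent eigenvectors of $a$ in $\ker\eta$.  There is $c\in\SL_n$ with
\[
 c(\ker\xi)=\ker\eta,\qquad cv=e_1+e_2,\qquad ca^{-1}v=e_3+e_4.
\]
The columns of $B_c(v)$ span $\operatorname{span}(v,e_1,\ldots,e_4)$, so
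$v\notin Z_c$.  The rows $\eta c,\eta ca^{-1}$ are nonzero multiples of
$\xi,\xi a^{-1}$.  They are independent and vanish on $v$, whereas
$\eta v=1$.  This is the required example.

(c) The triples $(c,v,\varphi)$ with $v\notin Z_c$ and $cP\subset W$ form a
vector bundle $Y$ over an open subset of $\SL_n\times\mathbb A^n$.  We first
show that $Y$ contains a nondegenerate triple.  By \eqref{eq:gamma},
\[
 \tr\gamma=n+q^{-1}\bigl((\varphi v)^2-(\varphi av)(\varphi a^{-1}v)\bigr).
\]
Choose $\varphi$ with $\varphi,\varphi a,\ldots,\varphi a^{n-1}$ independent,
and then $v$ with $\varphi v\ne0,1$ and $\tr\gamma\ne n,n-4$.  Since
$\gamma$ fixes $W$ and has determinant one, its two remaining eigenvalues
are distinct and different from $1$.  The corresponding eigenvectors
$e_+,e_-$ span $P$, and $P$ is a complement of $W$.

Choose $w$ with $\varphi a^iw=0$ for $0\le i\le n-2$ and
$\varphi a^{n-1}w=1$.  Then $w,aw,a^2w,a^3w$ are independent vectors in
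$\ker\varphi$, and $w,a^2w\in W$.  Take independent $k_+,k_-\in W$, and
$c\in\SL_n$ with
\[
 cv=w,\qquad ca^{-1}v=a^2w,\qquad c(e_++e_-+k_\pm)=e_\pm.
\]
This is possible because four independent vectors are sent to four
independent vectors.  We have $(c,v,\varphi)\in Y$.  Let $E_\pm$ be the
spectral projections of $\gamma$ onto the lines of $e_\pm$.  For any two
signs $\alpha,\beta$, the matrix $cE_\alpha c^{-1}E_\beta$ sends $e_\beta$ to
$ce_\alpha$ and kills $e_{-\beta}$.  These four matrices are therefore
independent.  They have the same span as \eqref{eq:four}, because $\gamma-1$
and $\gamma(\gamma-1)$ have the same span as $E_+,E_-$.  Thus our triple is
nondegenerate.

The projection $Y\to\SL_n$ is open.  Hence, for $c$ in a nonempty open set,
the nondegenerate triples form a dense open subset of the irreducible fiber
$Y_c$.  The nonconstant function $1-\varphi v$ omits only finitely many
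values $q$ on this subset.  For any other $q$, the solutions of
\eqref{eq:system} with $v\notin Z_c$ form an affine bundle over the
complement of $Z_c$, and its nondegenerate part has nonempty open image.
\end{proof}

\section{Centralizers and prime determinants}\label{sec:centralizers}

\begin{lemma}[A centralizer through a residue class]\label{lem:centralizer}
Let $g\in\SL_n(\Z)$ and $M\ge1$.  Let $\Lambda\le\SL_n(\Z)$ be a subgroup
whose closure contains $\prod_\ell G_\ell(M)$.  There is $a\in\Lambda$ with
distinct eigenvalues and the following property.  For every integer
$D\ne0$, there are infinitely many primes $q\equiv1\pmod{MD}$ for which some
$t\in M_n(\Z)$ satisfies
\[
 ta=at,\qquad t\equiv g\pmod M,\qquad \det t=q.
\]
\end{lemma}

\begin{proof}
For each prime $\ell\mid M$, choose $g_\ell\in gG_\ell(M)$ with distinct
eigenvalues, and let $T_\ell$ be its centralizer in $\SL_n(\Q_\ell)$.  The
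map $(h,s)\mapsto hsh^{-1}$ on $\SL_n(\Q_\ell)\times T_\ell$ is a submersion
wherever $s$ has distinct eigenvalues.  Hence
\[
 U_\ell=\{hsh^{-1}:h\in G_\ell(M),\ s\in T_\ell\cap G_\ell(M)
          \text{ with distinct eigenvalues}\}
\]
is a nonempty open subset of $G_\ell(M)$.  Fix also a prime $\ell_0\nmid M$.
A generator of the norm-one group of $\F_{\ell_0^n}$ gives an element of
$\SL_n(\F_{\ell_0})$ with irreducible characteristic polynomial.  Choose
$a\in\Lambda$ which reduces to this element and lies in every $U_\ell$.

Then $F=\Q[a]$ is a field of degree $n$, on which the determinant is the
norm.  The centralizer $R$ of $a$ in $M_n(\Z)$ is an order of $F$, and the
centralizer of $a$ in $M_n(\Z_\ell)$ is $R\otimes\Z_\ell$.  For $\ell\mid M$,
write $a=hsh^{-1}$ as above and put $\tau_\ell=hg_\ell h^{-1}$.  For all
other primes put $\tau_\ell=1$.  This defines a unit
$\tau\in R\otimes\wh\Z$ with
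\[
 \det\tau=1,\qquad \tau\equiv g\pmod M.
\]
Let $N=M|D|\,[\OO_F:R]$, so that $N\OO_F\subset MD\,R$.  By
Proposition~\ref{prop:input}(f), infinitely many primes $q$ are norms of
elements $t\in\OO_F$ congruent to $\tau$ modulo $N$.  Each such $t$ lies in
$R$ and is congruent to $\tau$ modulo $MD$ as a matrix.  The assertions
follow.
\end{proof}

\section{Rank-one corrections}\label{sec:corrections}

\begin{proposition}[Completion in a residue class]\label{prop:completion}
Let $\Lambda\le\SL_n(\Z)$ be finitely generated and Zariski dense.  For every
$g\in\SL_n(\Z)$ and $M\ge1$, there is $z\in\SL_n(\Z)$ with
$z\equiv g\pmod M$ such that $\langle\Lambda,z\rangle$ has finite index in
$\SL_n(\Z)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:input}(b), we may replace $M$ by a multiple to which
Lemma~\ref{lem:centralizer} applies.  Let $a\in\Lambda$ be given by that
lemma.  By Zariski density, choose $c\in\Lambda$ as in
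Lemma~\ref{lem:generic}.  Fix $v_0\in\Z^n\setminus Z_c$ and a nonzero
$5\times5$ minor $D$ of $B_c(v_0)$.

We claim that for every large prime $q$ and every left eigenvector
$\bar\eta\in\F_q^n$ of $a$, there is $\bar v\in\F_q^n$ with
\begin{equation}\label{eq:mod-q}
 \bar\eta B_c(\bar v)=(1,0,0,0,0),\qquad \rank B_c(\bar v)=5.
\end{equation}
Indeed, take $n$ independent left eigenvectors over $\overline\Q$, together
with the vectors supplied for them by Lemma~\ref{lem:generic}(b), and reduce
at a place above $q$.  For large $q$ all entries are integral at this place,
the eigenvalues stay distinct, and the ranks stay equal to five.  So
$\bar\eta$ is proportional to one of the reduced eigenvectors, and
\eqref{eq:mod-q} is solvable over $\overline\F_q$.  Thus some minor, a
polynomial of degree five, does not vanish identically on the affine
subspace defined by the first condition.  That subspace is defined over
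$\F_q$, so for $q>5$ the minor is nonzero at one of its $\F_q$-points.

Now take $q$ and $t$ from Lemma~\ref{lem:centralizer}, with $q$ large enough
for the claim and for Lemma~\ref{lem:generic}(c).  We seek a solution of
\eqref{eq:system} with $v\in\Z^n$ and with $\varphi$ in the lattice of rows
\[
 \mathcal L=\{\varphi\in\Q^n:\varphi t\in qM\Z^n\}.
\]
Since $\det t=q$ and $q\nmid M$, its completions are
\[
 \mathcal L_\ell=M\Z_\ell^n\quad(\ell\ne q),
 \qquad
 \mathcal L_q=\{\varphi\in\Z_q^n:\varphi t\equiv0\pmod q\}.
\]
Let $\Omega_\ell$ be the set of $v\in\Z_\ell^n$ such that $B_c(v)$ has rank
five over $\Q_\ell$ and \eqref{eq:system} has a solution in $\mathcal L_\ell$.
It is open, because $\mathcal L_\ell$ is open and a solution of a linear
system of full rank can be perturbed along with the coefficients.  There
are three kinds of primes.

\begin{enumerate}[label=(\roman*)]
\item If $\ell\nmid MDq$, then $\Omega_\ell$ contains every $v$ for which
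      $B_c(v)$ has rank five modulo $\ell$.  The vector $v_0$ is one of them.
\item If $\ell\mid MD$, then $v_0\in\Omega_\ell$.  Indeed, Cramer's rule gives
      an integral row $\varphi_0$ with $\varphi_0B_c(v_0)=(D,0,0,0,0)$, and
      $\frac{1-q}{D}\varphi_0$ lies in $M\Z^n$.
\item Let $\ell=q$.  As $\det t=q$, the left kernel of $t$ modulo $q$ is a
      line.  It is stable under $a$, hence spanned by a left eigenvector
      $\bar\eta$.  Let $v\in\Z_q^n$ lift a solution of \eqref{eq:mod-q}.  The
      map $\varphi\mapsto\varphi B_c(v)$ from $\Z_q^n$ to $\Z_q^5$ is onto, so
      $\bar\eta$ lifts to an exact solution of \eqref{eq:system}.  This
      solution lies in $\mathcal L_q$, and so $v\in\Omega_q$.
\end{enumerate}

Apply Lemma~\ref{lem:coprime} to the $5\times5$ minors of $B_c(v)$, with $S$
the set of prime divisors of $MDq$.  The codimension hypothesis is
Lemma~\ref{lem:generic}(a).  We obtain $v\in\Z^n$ which lies in every
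$\Omega_\ell$ and in the open set of Lemma~\ref{lem:generic}(c).  For this
$v$, the linear system \eqref{eq:system} is solvable in every
$\mathcal L_\ell$, and therefore in $\mathcal L$.  Its solutions in
$\mathcal L$ form a coset of a lattice of rank $n-5$, so they are Zariski
dense among all its solutions.  Choose one of them, $\varphi$, such that
$(c,v,\varphi)$ is nondegenerate.

With $\sigma$ as in \eqref{eq:sigma}, define
\[
 z=\sigma t=t+v\,(q^{-1}\varphi t).
\]
Since $\varphi\in\mathcal L$, this matrix is integral and
$z\equiv t\equiv g\pmod M$.  Moreover $\det z=q^{-1}q=1$.  As $t$ commutes
with $a$,
\[
 a^{-1}zaz^{-1}=a^{-1}\sigma a\sigma^{-1}=\gamma.
\]
Hence $\langle\Lambda,z\rangle$ contains $\gamma$ and $c\gamma c^{-1}$.  It
has finite index by Lemma~\ref{lem:transvections}.
\end{proof}

\section{Proof of the lifting theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
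Let $Q$ be a finite quotient of $\Gamma$ with a generating $k$-tuple.  Choose
$m$ as in Lemma~\ref{lem:density} and such that $\Gamma\to Q$ factors through
$\Gamma/G(m)$.  Since $d(\Gamma/G(m))\le k$, Gasch\"utz's lemma
\cite{Gaschutz} lifts the tuple to a generating tuple $(g_1,\ldots,g_k)$ of
$\Gamma/G(m)$.

Let $x_1\in\Gamma$ be a non-scalar lift of $g_1$.  It is scalar modulo only
finitely many primes.  Choose a prime $\ell_0\nmid m$ modulo which it is not
scalar.  By Proposition~\ref{prop:input}(d), we may choose a lift $x_2$ of
$g_2$ such that $x_1,x_2$ generate $\SL_n(\F_{\ell_0})$, and such that $x_2$
is non-scalar modulo each prime $\ell\nmid m$ at which $x_1$ is scalar.  By
Proposition~\ref{prop:input}(c), the group $\Lambda=\langle x_1,x_2\rangle$ is
dense in $\SL_n(\Z_{\ell_0})$, and hence Zariski dense.

Let $T$ be the set of primes $\ell\nmid m$ such that $\Lambda$ does not map
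onto $\SL_n(\F_\ell)$.  It is finite by Proposition~\ref{prop:input}(b).  For
$\ell\in T$, one of $x_1,x_2$ is non-scalar modulo $\ell$, so some $h_\ell$
generates $\SL_n(\F_\ell)$ together with them.
Proposition~\ref{prop:completion} provides $x_3\in\SL_n(\Z)$ with
\[
 x_3\equiv g_3\pmod m,\qquad x_3\equiv h_\ell\pmod\ell\quad(\ell\in T),
\]
such that $\langle x_1,x_2,x_3\rangle$ has finite index.  For $i>3$, let $x_i$
be any lift of $g_i$.

All the $x_i$ lie in $\Gamma$, since $G(m)\le\Gamma$.  The subgroup they
generate has finite index, and it is dense in $\wh\Gamma$ by
Lemma~\ref{lem:density}.  It therefore equals $\Gamma$.  Taking $Q$ trivial
gives $d(\Gamma)\le\max\{3,d(\wh\Gamma)\}$, and the last assertion follows.
\end{proof}

\section{Profinite rank two: Hilbert modular groups}\label{sec:hilbert}

Let $K\ne\Q$ be totally real, with ring of integers $\OO$.  Serre \cite{Serre}
proved that every finite-index subgroup of $\SL_2(\OO)$ is a congruence
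subgroup and has finite abelianization.  Thus
$L\mapsto L\cap\SL_2(\OO)$ is a bijection from the open subgroups of
$\SL_2(\wh\OO)$ to the finite-index subgroups of $\SL_2(\OO)$, and $L$ is the
profinite completion of $L\cap\SL_2(\OO)$.  We also use Vaserstein's theorem
\cite{Vaserstein}: the upper and lower unitriangular matrices with
off-diagonal entry in a given nonzero ideal generate a subgroup of finite
index in $\SL_2(\OO)$.

For $2\times2$ matrices $x,y$ of determinant one, put
\[
 \delta(x,y)=\det(xy-yx)=2-\tr(xyx^{-1}y^{-1}).
\]
The matrix $xy-yx$ is familiar from J\o rgensen's work on Kleinian groups
\cite{Jorgensen}.  For a related comparison of local and global generation,
in the setting of maximal orders, see \cite{KMP}.

\begin{lemma}[Local invariants of a pair]\label{lem:invariants}
Let $\pp$ be a prime of $\OO$.  Suppose that $(x,y)$ and $(x',y')$
topologically generate the same subgroup of $\SL_2(\OO_\pp)$, and that
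$\delta(x,y)\ne0$.  Then $\delta(x',y')/\delta(x,y)$ is a unit of $\OO_\pp$.
If $\pp\nmid2$ and $x\equiv y\equiv1\pmod\pp$, this unit is a square.
\end{lemma}

\begin{proof}
Let $A=\OO_\pp[x,y]\subset M_2(\OO_\pp)$.  This algebra is closed and contains
$x^{-1}$ and $y^{-1}$, so it contains $x',y'$.  Put $J=xy-yx$.  By the
Cayley--Hamilton theorem,
\[
 xJ+Jx=x^2y-yx^2=(\tr x)J,
\]
so $Jx=x^{-1}J$.  Similarly $Jy=y^{-1}J$.  Hence $AJ$ is a two-sided ideal,
and $A/AJ$ is commutative.  Therefore $x'y'-y'x'=wJ$ for some $w\in A$, and
\[
 \delta(x',y')=\det(w)\,\delta(x,y).
\]
Exchanging the two pairs shows that $\det w$ is a unit.  If
$x\equiv y\equiv1\pmod\pp$, then $w$ is scalar modulo $\pp$, so $\det w$ is a
square modulo $\pp$.  Hensel's lemma completes the proof.
\end{proof}

There is a unit $\epsilon\in\OO^\times$ with $\Q(\epsilon^2)=K$, because each
of the finitely many proper subfields has smaller unit rank.  As in
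\cite{SV}, we use such a unit to spread one unipotent element over an ideal.

\begin{lemma}[A two-generated lattice]\label{lem:pair}
Let $\epsilon\in\OO^\times$ satisfy $\Q(\epsilon^2)=K$, and put
$\beta=\epsilon-\epsilon^{-1}$.  The matrices
\[
 x=\begin{pmatrix}\epsilon&1\\0&\epsilon^{-1}\end{pmatrix},
 \qquad
 y=\begin{pmatrix}1&0\\ \beta&1\end{pmatrix}
\]
generate a subgroup of finite index in $\SL_2(\OO)$, and
$\delta(x,y)=-\beta^2$.
\end{lemma}

\begin{proof}
Direct multiplication gives
\[
 yxy^{-1}=\begin{pmatrix}\epsilon^{-1}&1\\0&\epsilon\end{pmatrix},
 \qquad
 x\,yxy^{-1}=\begin{pmatrix}1&2\epsilon\\0&1\end{pmatrix}.
\]
The first identity yields $\tr(xyx^{-1}y^{-1})=\epsilon^2+\epsilon^{-2}$, and
hence the value of $\delta$.  Conjugating the second matrix by powers of
$x$, we see that $\langle x,y\rangle$ contains the upper unitriangular
matrices with entry in $2\epsilon\Z[\epsilon^2]$.  This set contains a
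nonzero ideal.  Their conjugates by $y$ fix the line of $(1,\beta)^T$.  Let
$h\in\SL_2(K)$ be the upper unitriangular matrix carrying that line to the
line of $(0,1)^T$.  By Vaserstein's theorem, $h\langle x,y\rangle h^{-1}$
contains a finite-index subgroup of $\SL_2(\OO)$.  Since $h$ commensurates
$\SL_2(\OO)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
(i) Let $x,y$ be as in Lemma~\ref{lem:pair}, and let $L$ be the closure of
$\langle x,y\rangle$ in $\SL_2(\wh\OO)$.  Choose $r>[K:\Q]$ and distinct odd
primes $p_1,\ldots,p_r$ which split completely in $K$ and do not divide
$|L^{\mathrm{ab}}|$.  Fix primes $\pp_i\mid p_i$, so that
$\OO_{\pp_i}=\Z_{p_i}$.  For $u=(u_i)\in\prod_i\Z_{p_i}^\times$, define
$x_u,y_u\in\SL_2(\wh\OO)$ by replacing the components of $x,y$ at $\pp_i$ with
\[
 x_i=\begin{pmatrix}\lambda_i&0\\0&\lambda_i^{-1}\end{pmatrix},
 \qquad
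 y_i=\begin{pmatrix}1+p_i^2u_i&p_i\\p_iu_i&1\end{pmatrix},
 \qquad \lambda_i=1+p_i.
\]
Then
\begin{equation}\label{eq:local-delta}
 \delta(x_i,y_i)=(\lambda_i-\lambda_i^{-1})^2p_i^2\,u_i.
\end{equation}

The closure $L_i$ of $\langle x_i,y_i\rangle$ is a pro-$p_i$ group.  It is open
in $\SL_2(\Z_{p_i})$, because its Lie algebra contains the nonzero diagonal
matrix $\log x_i$ and the matrix $\log y_i$, whose off-diagonal entries are
both nonzero.  The projection $L_0$ of $L$ away from $\pp_1,\ldots,\pp_r$ has
no quotient of order $p_i$.  By Goursat's lemma, the closure of
$\langle x_u,y_u\rangle$ is the open subgroup $L_0\times L_1\times\cdots\times
L_r$.  Its intersection $\Gamma_u$ with $\SL_2(\OO)$ has finite index and
satisfies $d(\wh{\Gamma_u})=2$.

Suppose that $\Gamma_u=\langle x',y'\rangle$, and put
$\delta'=\delta(x',y')\in\OO$.  By Lemma~\ref{lem:invariants}, the valuation
of $\delta'$ at each prime equals that of $\delta(x_u,y_u)$.  So $\delta'$
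generates a nonzero ideal which does not depend on $u$.  The generators of
this ideal represent at most
$|\OO^\times/(\OO^\times)^2|=2^{[K:\Q]}$ classes in $K^\times/(K^\times)^2$.
On the other hand, by Lemma~\ref{lem:invariants} and \eqref{eq:local-delta},
the class of $\delta'$ determines the square class of every $u_i$.  There are
$2^r>2^{[K:\Q]}$ possibilities for these square classes.  Hence some
$\Gamma_u$ is not two-generated.

(ii) We have $K=\Q(\epsilon)$, where $\epsilon$ is a root of
\[
 f(X)=X^3-16X^2-19X-1.
\]
This is the simplest cubic field with parameter $16$.  Its ring of integers
is $\Z[\epsilon]$, and its class number is $7$ \cite{Shanks}.  By
\cite{LP}, every element of $\Z[\epsilon]$ whose norm has absolute value less
than $2\cdot16+3=35$ is a unit times a rational integer.

Since $f(0)=-1$, $f(-1)=1$ and $f(1)=-35$, the elements $\epsilon$ and
$\epsilon+1$ are units, and
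\[
 \beta\OO=(\epsilon-1)\OO=\pp\qq
\]
with primes $\pp,\qq$ of norms $5$ and $7$.  No element has norm $\pm5$, so the
class $[\pp]$ has order $7$.  Let $\theta$ generate the Galois group of $K$.
If $[\theta\pp]=[\pp]$, then $[\pp]^3=[5\OO]=1$, which is false.  Hence
\begin{equation}\label{eq:class}
 [(\theta\pp)\qq]^2=\bigl([\theta\pp][\pp]^{-1}\bigr)^2\ne1.
\end{equation}

Let $\Gamma=\langle x,y\rangle$ be given by Lemma~\ref{lem:pair}, and let $L$ be
its closure.  Let $\Theta$ be the automorphism of
$\wh\OO=\prod_p(\OO\otimes\Z_p)$ which acts as $\theta$ at $p=5$ and trivially
at all other $p$.  Put $\Gamma'=\Theta(L)\cap\SL_2(\OO)$.  Then
\[
 \wh{\Gamma'}=\Theta(L)\cong L=\wh\Gamma .
\]
The pair $(\Theta x,\Theta y)$ topologically generates $\Theta(L)$, and
$\delta(\Theta x,\Theta y)=-\Theta(\beta)^2$ has the valuations of the ideal
$((\theta\pp)\qq)^2$.  If $\Gamma'$ were generated by two elements $x',y'$, then
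$\delta(x',y')$ would generate this ideal, by Lemma~\ref{lem:invariants}.  This
contradicts \eqref{eq:class}.
\end{proof}

\begin{remark}[Comparison with Aka and Weiss Behar]
Non-isomorphic arithmetic groups with isomorphic profinite completions are
well known, as is their construction by an automorphism of the adelic group;
see \cite{Aka,WB}.  The new point in Theorem~\ref{thm:hilbert}(ii) is that such
an automorphism can change the rank.
\end{remark}

\begin{remark}[The remaining cases]
Our proof of Theorem~\ref{thm:main} spends two generators on $\Lambda$ and
corrects a third, so it does not apply to pairs.  The bound $n\ge6$ is needed
in Lemma~\ref{lem:generic}(a): for $n=5$, the set $Z_c$ is cut out by a single
determinant.  Those cases would require a different source of unipotent
elements.
\end{remark}

\end{document}
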